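\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pol}{\mathcal P}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[The $\Lambda(p)$-set problem for $1\leq p<2$]{Dispersed invariant subspaces of $L_p$ and the $\Lambda(p)$-set problem for $1\leq p<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em 2020 Mathematics Subject Classification:} Primary 43A46; Secondary 42A55, 46B09, 46E30.\\
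{\em Key Words:} $\Lambda(p)$ set, dispersed subspace, equi-integrability, translation-invariant subspace.}

\begin{document}

\begin{abstract}
For every $1<\alpha\leq2$ we construct a set of positive integers which is a $\Lambda(p)$ set exactly when $p<\alpha$. Together with Bourgain's theorem for $p>2$, this shows that Rudin's classes $\Lambda(p)$, $1\leq p<\infty$, are pairwise distinct. The case $\alpha=2$ gives a set which is $\Lambda(p)$ for all $p<2$ but is not $\Lambda(2)$. The corresponding translation-invariant subspace of $L_p$ is dispersed, or has equi-integrable unit ball, exactly when $p<\alpha$. In $L_1$ it is reflexive, and it has type $p$ exactly when $p<\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

A closed subspace $M$ of $L_p$ is \emph{dispersed} \cite{GMM} if $\operatorname{dist}(x_n,M)\not\to0$ for every normalized disjoint sequence $(x_n)$. Caldera and Gonz\'alez \cite{CG} compared this property with equi-integrability of the unit ball of $M$, and found that the two agree for all subspaces precisely when $1\leq p<2$. For a fixed space of functions, both properties depend on $p$. For instance, if $1<\alpha<2$, then independent $\alpha$-stable variables, truncated at heights tending to infinity, span a dispersed subspace of $L_p$ only for $p<\alpha$. We show that every such threshold also occurs for translation-invariant subspaces.

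\medskip

In that setting the question goes back to Rudin \cite{Rudin}. A set $E\subset\Z$ is a \emph{$\Lambda(p)$ set} if $\|f\|_p\leq C\|f\|_r$ for some $0<r<p$, some $C$, and all trigonometric polynomials $f$ with frequencies in $E$. By H\"older's inequality the choice of $r$ is irrelevant, and $\Lambda(q)\subset\Lambda(p)$ for $p<q$. Rudin asked whether these inclusions are proper. He constructed $\Lambda(p)$ sets which are $\Lambda(q)$ for no $q>p$ when $p\geq4$ is an even integer, and Bourgain \cite{Bourgain} did so for every $p>2$; see also \cite{Talagrand,JLOV,BIK}.

\medskip

Below $2$, Bachelis and Ebenstein \cite{BE} deduced from a theorem of Rosenthal \cite{Rosenthal} that a $\Lambda(p)$ set with $1\leq p<2$ is $\Lambda(p+\varepsilon)$ for some $\varepsilon>0$ depending on the set. Hare \cite{Hare} extended this to $0<p<1$. Thus no set has a largest exponent smaller than $2$. This does not decide whether the classes differ. It says that if a $\Lambda(1)$ set fails to be $\Lambda(2)$, then its exponents form an interval $(0,\alpha)$ with $1<\alpha\leq2$. We know of no published example of such a set. Our theorem provides one for every $\alpha$, so the result of Bachelis and Ebenstein is the only restriction in this range.

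\medskip

The proof raises the exponent in small steps. We start with a subset of $\{0,1\}^N$ cut out by a linear code. It carries a polynomial for which $\|f\|_\alpha/\|f\|_1$ is exponentially large in $N$. It also satisfies, for some small $p>0$, a system of $L_p$ inequalities on the cosets of subgroups of bounded order. We call such a system a \emph{certificate}. By deleting frequencies we turn a certificate for $p$ into one for a larger exponent, at an arbitrarily small cost in the exponential rate. The gain in the exponent does not depend on the constants of the old certificate, and so the step can be repeated until the exponent is as close to $\alpha$ as we wish.

Several ingredients have precedents. The passage from the distance of a code to a spectral gap is standard for Cayley graphs; see \cite{AR}. Subspaces of $\ell_1^n$ defined by local constraints on expanders were studied in \cite{GLR}, and the dependence on $p$ for kernels of sparse random matrices in \cite{GManM}. Those subspaces are not translation-invariant. Lemma~\ref{lem:expansion} adapts the hashing of block sources from the theory of randomness extraction \cite{ChG,NZ}.

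\medskip

Section~2 reduces the problem to finite sets and proves a lemma on expansion in finite vector spaces. Certificates are introduced in Section~3, whose main result, Theorem~\ref{thm:step}, is the step just described. Section~4 constructs the initial set and carries out the iteration. To state the outcome, let $M_p(E)$ be the closed span of $\{\cos nt,\sin nt:n\in E\}$ in the real space $L_p(\T)$.

\begin{theorem}\label{thm:main}
Let $1<\alpha\leq2$. There is a set $E$ of positive integers such that, for $1\leq p\leq2$, the following assertions are equivalent:
\begin{enumerate}[(i)]
\item $p<\alpha$.
\item $E$ is a $\Lambda(p)$ set.
\item The unit ball of $M_p(E)$ is equi-integrable in $L_p(\T)$.
\item $M_p(E)$ is a dispersed subspace of $L_p(\T)$.
\item $M_1(E)$ has type $p$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:distinct}
If $1\leq p<q<\infty$, there is a $\Lambda(p)$ set of integers which is not a $\Lambda(q)$ set.
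\end{corollary}

For $q\leq2$ this is Theorem~\ref{thm:main} with $\alpha=q$, and for $q>2$ it follows from \cite{Bourgain}.

\subsection*{Notation.}
We write $\T=\mathbb R/2\pi\Z$. Compact groups, including finite ones, carry their Haar probability measure. Functions are complex-valued, except in the spaces $M_p(E)$. We identify $\gamma\in\Z^N$ with the character $x\mapsto e^{i\gamma\cdot x}$ of $\T^N$, and $\gamma|_H$ is its restriction to a subgroup $H$. For a nonempty set $E\subset\Z^N$, $\Pol_E$ is the space of trigonometric polynomials with frequencies in $E$, and
\[
\kappa_p(E)=\sup\{\|f\|_p/\|f\|_1:\ 0\neq f\in\Pol_E\}.
\]
For $p>1$, $E$ is a $\Lambda(p)$ set if and only if $\kappa_p(E)<\infty$. The field with $Q$ elements is $\F_Q$, and $d(u^p)$ stands for $pu^{p-1}\,du$.

\section{Preliminaries}

\subsection{From finite sets to sets of integers}
For $1\leq p\leq2$ put $\Theta_p(z)=\min(|z|^2,|z|^p)$. We need the comparison between independent and disjoint sums due to Johnson and Schechtman. We state it for $L_p$, with the norm of $L_p+L_2$ written in Orlicz form. The complex case follows by taking real and imaginary parts.

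\begin{theorem}[\cite{JS}]\label{thm:JS}
For $1\leq p\leq2$ there is $C\geq1$ such that every finite sequence of independent symmetric random variables $X_j\in L_p$ satisfies
\[
C^{-1}\rho\leq\Big\|\sum_jX_j\Big\|_p\leq C\rho,\qquad\text{where}\quad
\rho=\inf\Big\{t>0:\sum_j\Ex\,\Theta_p(X_j/t)\leq1\Big\}.
\]
\end{theorem}

The second half of the next proof is the classical lacunary substitution; compare \cite{Meyer}.

\begin{proposition}\label{prop:glue}
Let $E_k\subset\{0,1\}^{N_k}$, $k\geq1$, be nonempty. There are sets $E_k'$ of positive integers with $|E_k'|=|E_k|$ such that, for every $1<p\leq2$:
\begin{enumerate}[(i)]
\item $\kappa_p(E_k')\geq\kappa_p(E_k)/4$ for all $k$.
\item If $\sup_k\kappa_p(E_k)<\infty$, then $\bigcup_kE_k'$ is a $\Lambda(p)$ set.
\end{enumerate}
\end{proposition}

\begin{proof}
Replace $E_k$ by $E_k\times\{1\}$. This does not change $\kappa_p(E_k)$, and it makes every $f\in\Pol_{E_k}$ a symmetric random variable. Place these sets on disjoint blocks of coordinates of $\T^\N$, and let $\widetilde E$ be their union.

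\medskip
\noindent\textbf{Claim 1.} \emph{If $\kappa=\sup_k\kappa_p(E_k)<\infty$, then $\kappa_p(\widetilde E)<\infty$.}

Let $C$ be valid in Theorem~\ref{thm:JS} for the exponents $1$ and $p$, and put $t=C\kappa(C+4)$. Take $0\neq f\in\Pol_{E_k}$ with $w=\Ex\,\Theta_1(f)\leq1$, and let $J=\lfloor1/w\rfloor$. For independent uniformly distributed points $y_1,\dots,y_J$, put
\[
F_y=\sum_{j=1}^Jf(\cdot+y_j)\in\Pol_{E_k}.
\]
For fixed $x$, $F_y(x)$ is a sum of $J$ independent copies of $f$, so $\Ex_y\|F_y\|_1\leq C$. Changing one $y_j$ changes $\|F_y\|_1$ by at most $2\|f\|_1\leq2(\sqrt w+w)\leq4\sqrt w$. By orthogonality of martingale differences, the variance of $\|F_y\|_1$ is at most $16Jw\leq16$. Therefore
\[
\big(\Ex_y\|F_y\|_p^p\big)^{1/p}\leq\kappa\big(\Ex_y\|F_y\|_1^2\big)^{1/2}\leq\kappa(C+4).
\]
Theorem~\ref{thm:JS} gives $J\,\Ex\,\Theta_p(f/t)\leq1$. Since $J\geq1/(2w)$ and $\Theta_p(z)\leq t^2\Theta_p(z/t)$, we obtain
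\begin{equation}\label{eq:orlicz}
\Ex\,\Theta_p(f)\leq2t^2\,\Ex\,\Theta_1(f).
\end{equation}
Now let $F=\sum_kf_k$ be a finite sum with $f_k\in\Pol_{E_k}$ and $\|F\|_1=1/C$. The $f_k$ are independent and symmetric, so $\sum_k\Ex\,\Theta_1(f_k)\leq1$. By \eqref{eq:orlicz}, $\sum_k\Ex\,\Theta_p(f_k/2t^2)\leq1$, and hence $\|F\|_p\leq2Ct^2$.

\medskip
\noindent\textbf{Claim 2.} \emph{Let $a_j$ be positive integers with $a_j\geq2^{j+5}(a_1+\dots+a_{j-1})$. If $F(z_1,\dots,z_n)$ is a polynomial of degree at most one in each variable and $1\leq p\leq2$, then}
\[
\tfrac12\|F\|_{L_p(\T^n)}\leq\|F(e^{ia_1t},\dots,e^{ia_nt})\|_{L_p(\T)}\leq2\|F\|_{L_p(\T^n)}.
\]

Let $F_j(t,z_{j+1},\dots,z_n)$ be obtained by substituting in the first $j$ variables. Suppressing $z_{j+1},\dots,z_n$, write $F_{j-1}=A(t)+z_jB(t)$. Here $A$ and $B$ have degree at most $\nu=a_1+\dots+a_{j-1}$ in $t$, and $\|A\|_p,\|B\|_p\leq\|F_{j-1}\|_p$. For $0\leq u\leq2\pi/a_j$ put
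\[
G_u=A(t-u)+e^{ia_jt}B(t-u).
\]
The change of variable $t\mapsto t+u$ shows that the mean of $\|G_u\|_p^p$ over $u$ is $\|F_{j-1}\|_p^p$. By Bernstein's inequality,
\[
\|G_u-F_j\|_p\leq2\nu u\|F_{j-1}\|_p\leq2^{-j-1}\|F_{j-1}\|_p.
\]
Thus $\big|\|F_j\|_p-\|F_{j-1}\|_p\big|\leq2^{-j-1}\|F_{j-1}\|_p$ for every $j$, which proves the claim.

\medskip
The map $\gamma\mapsto\sum_ja_j\gamma_j$ is injective on $\widetilde E$. Let $E_k'$ be the image of $E_k$. Then (i) follows from Claim~2, and (ii) from both claims.
\end{proof}

\subsection{Expansion by a small family of subspaces}
A sparse subset of a finite vector space is mapped almost injectively to the quotient by a random subspace of suitable size. We need to find such a subspace in a very short list.

\begin{lemma}\label{lem:expansion}
Let $\ell$ be a prime and $B,\eta>0$. If $Q=\ell^n$ is large enough, then every $\F_\ell$-vector space $H$ with $|H|\leq Q^B$ has a family $\mathcal X(H)$ of at most $Q^\eta$ subspaces, each of order $Q^2$, with the following property. For every nonempty $S\subset H$ with $|S|\leq Q^{-3}|H|$ there is $X\in\mathcal X(H)$ such that $S$ meets at least $Q^{-\eta}|S|$ cosets of $X$.
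\end{lemma}

\begin{proof}
If $|H|<Q^3$, take the empty family. Otherwise fix integers $b>B/\eta$ and $c$ with $\ell^{c-1}\geq2b$, and put $m=\lfloor\dim H/b\rfloor$. For large $n$ we have $1\leq m\leq Bn/b$. Let $\mathbb K=\F_{\ell^m}$, and identify $\mathbb K^b$ with a subspace of $H$ of index at most $\ell^b$. For $0\leq d\leq m$ fix a $d$-dimensional subspace $U_d$ of $\mathbb K$. Let $\mathcal X(H)$ consist of the subspaces
\[
\theta U_{d_1}\times\dots\times\theta U_{d_b},\qquad\theta\in\mathbb K\setminus\{0\},\quad d_1+\dots+d_b=2n.
\]
Their number is at most $\ell^m(m+1)^b$, which is at most $Q^\eta$ for large $n$.

Given $S$, we may translate it so that $|S\cap\mathbb K^b|\geq\ell^{-b}|S|$. View $S\cap\mathbb K^b$ as the set of leaves of the tree of its initial segments. For $i=b,b-1,\dots,1$ in turn, classify the surviving nodes of depth $i-1$ by the integer part of the base $\ell$ logarithm of their number of surviving children, and keep only the class with the most leaves. Each step removes whole subtrees, so it does not affect the branching of the deeper nodes that remain. We obtain a set $S_1\subset S\cap\mathbb K^b$ and integers $k_1,\dots,k_b$ such that
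\[
|S_1|\geq\ell^{-b}(m+1)^{-b}|S|,
\]
and every node of depth $i-1$ in the tree of $S_1$ has between $\ell^{k_i}$ and $\ell^{k_i+1}$ children.

Since $\ell^{\sum k_i}\leq|S_1|\leq\ell^{bm+b-3n}$, we have $\sum_i(m-k_i-c)\geq2n$ for large $n$. Choose integers $0\leq d_i\leq\max(0,m-k_i-c)$ with sum $2n$. Choose $\theta$ uniformly at random, and let $X$ be the corresponding subspace.

Fix $x\in S_1$. Suppose that $x'\in S_1\setminus\{x\}$ lies in $x+X$, and let $i$ be the first index with $x_i'\neq x_i$. Then $d_i>0$ and $x_i'-x_i\in\theta U_{d_i}$. For each $i$ there are at most $\ell^{k_i+1}$ candidates for $x_i'$, and each satisfies the last condition with probability at most $\ell^{d_i-m}$. So such an $x'$ exists with probability at most $b\ell^{1-c}\leq1/2$. Hence, for some $\theta$, at least half of the points of $S_1$ share their coset with no other point of $S_1$. Finally, $|S_1|/2\geq Q^{-\eta}|S|$ for large $n$.
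\end{proof}

\section{Tests and certificates}

In this section we fix $1<\alpha\leq2$ and a prime $\ell$. Let
\[
V=\{x\in\T^N:\ell x=0\},
\]
and let $\Gamma$ be a subspace of the dual group $\widehat V=\F_\ell^N$. Sets $E\subset\Z^N$ are finite and nonempty. Constants may depend on $\alpha$ and $\ell$, but never on $N$, $\Gamma$ or $E$.

A \emph{test} is a pair $(H,W)$, where $H$ is a subgroup of $V$ and $W\subset\widehat H$. Given a function $\varphi$ on $H$ and $u>0$, let $g_u$ be the indicator function of $\{|\varphi|>u\}$, and put
\[
m_\varphi(u)=\sum_{\chi\in\widehat H}|\widehat{g_u}(\chi)|^2,\qquad
e_\varphi(u)=\sum_{\chi\in W}|\widehat{g_u}(\chi)|^2.
\]
Thus $m_\varphi(u)$ is the measure of $\{|\varphi|>u\}$ in $H$, and $0\leq e_\varphi\leq m_\varphi\leq1$.

\begin{definition}
Let $p,K,\lambda>0$ and $D\geq1$.
\begin{enumerate}[(i)]
\item A set $E$ \emph{passes} the test $(H,W)$ \emph{with parameters} $(p,K)$ if
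\begin{equation}\label{eq:test}
\int_0^tm_\varphi(u)\,d(u^p)\leq K\int_0^te_\varphi(u)\,d(u^p)
\end{equation}
for all $t>0$ and all functions $\varphi=f(x+\cdot)|_H$ with $f\in\Pol_E$ and $x\in\T^N$.
\item A finite nonempty family of tests, with repetitions allowed, has \emph{overlap at most} $\lambda$ if every nonzero $\gamma\in\Gamma$ satisfies $\gamma|_H\in W$ for at most a proportion $\lambda$ of its members $(H,W)$.
\item If $K\lambda<1$, a \emph{$(p,K,\lambda,D)$-certificate} for $E$ is a family of tests with overlap at most $\lambda$, all of which satisfy $|H|\leq D$ and are passed by $E$ with parameters $(p,K)$.
\end{enumerate}
\end{definition}

A test passed by $E$ is passed by its subsets with the same parameters. Tests can also be merged.

\begin{lemma}\label{lem:merge}
Suppose that $E$ passes the tests $(H_1,W_1),\dots,(H_k,W_k)$ with parameters $(p,K)$. Let $0<\beta<1/K$, let $H$ be a subgroup of $V$ containing all the $H_i$, and put
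\[
W=\big\{\chi\in\widehat H:\ \chi|_{H_i}\in W_i\text{ for more than }\beta k\text{ indices }i\big\}.
\]
Then $E$ passes $(H,W)$ with parameters $(p,K/(1-K\beta))$.
\end{lemma}

\begin{proof}
Let $\varphi=f(x+\cdot)|_H$, with level indicators $g_u$, and for $y\in H$ let $\varphi_{y,i}=f(x+y+\cdot)|_{H_i}$. The mean of $m_{\varphi_{y,i}}(u)$ over $y$ is $m_\varphi(u)$. The Fourier coefficient of $g_u(y+\cdot)|_{H_i}$ at $\xi\in\widehat{H_i}$ is $\sum_{\chi|_{H_i}=\xi}\widehat{g_u}(\chi)\chi(y)$. By orthogonality,
\[
\frac1k\sum_{i=1}^k\Ex_y\,e_{\varphi_{y,i}}(u)
=\frac1k\sum_{i=1}^k\ \sum_{\chi|_{H_i}\in W_i}|\widehat{g_u}(\chi)|^2
\leq\beta m_\varphi(u)+e_\varphi(u).
\]
Average \eqref{eq:test} for $\varphi_{y,i}$ over $y$ and $i$, and move the term containing $\beta$ to the left.
\end{proof}

Merging all the tests of a certificate gives a reverse H\"older inequality on the cosets of $V$.

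\begin{proposition}\label{prop:cosets}
Suppose that $E$ has a $(p,K,\lambda,D)$-certificate, and that the reduction of $E$ modulo $\ell$ lies in one coset of $\Gamma$. Put $K_1=K/(1-K\lambda)$. Then, for all $f\in\Pol_E$ and $x\in\T^N$,
\[
\|f(x+\cdot)\|_{L_p(V)}\leq(2K_1)^{1+1/p}\,\|f(x+\cdot)\|_{L_1(V)}.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:merge} to the whole certificate, with $H=V$ and $\beta=\lambda$. The resulting set $W$ contains no nonzero element of $\Gamma$. If $\varphi=f(x+\cdot)|_V$, then $|\varphi|$ is invariant under the annihilator of $\Gamma$, so $\widehat{g_u}$ is supported in $\Gamma$. Hence $e_\varphi(u)\leq|\widehat{g_u}(0)|^2=m_\varphi(u)^2$. For $u>u_0=2K_1\|\varphi\|_1$ we have $m_\varphi(u)\leq1/(2K_1)$. Therefore
\[
\|\varphi\|_p^p\leq K_1\int_0^\infty m_\varphi(u)^2\,d(u^p)\leq K_1u_0^p+\tfrac12\|\varphi\|_p^p.\qedhere
\]
\end{proof}

Merging a few random tests makes the overlap as small as we like, while the constant in \eqref{eq:test} stays bounded and the number of tests stays linear in $N$.

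\begin{lemma}\label{lem:amplify}
Given $K,\lambda,D$ with $K\lambda<1$, there is $A\geq1$ with the following property. If $E$ has a $(p,K,\lambda,D)$-certificate and $0<\delta\leq1/2$, then there is a family of at most $AN/\delta$ tests with overlap at most $\delta$, all of which satisfy $|H|\leq\delta^{-A}$ and are passed by $E$ with parameters $(p,A)$.
\end{lemma}

\begin{proof}
Put $\beta=(\lambda+1/K)/2$ and $k=\lceil\log(2/\delta)/(2(\beta-\lambda)^2)\rceil$. Choose $k$ tests of the certificate independently and uniformly, and merge them by Lemma~\ref{lem:merge}, taking for $H$ the sum of their subgroups. Then $|H|\leq D^k$, and $E$ passes the random test $(H,W)$ with parameters $(p,K/(1-K\beta))$. For each nonzero $\gamma\in\Gamma$, Hoeffding's inequality gives
\[
\mathbb P(\gamma|_H\in W)\leq e^{-2(\beta-\lambda)^2k}\leq\delta/2.
\]
Take $J=\lceil6N\delta^{-1}\log\ell\rceil$ independent copies of this test. By Chernoff's inequality, the probability that $\gamma|_H\in W$ for more than $\delta J$ of them is at most $e^{-\delta J/6}\leq\ell^{-N}$. Since $\Gamma$ has fewer than $\ell^N$ nonzero elements, some choice has overlap at most $\delta$. It remains to take $A$ large in terms of $K,\lambda,D$ and $\ell$.
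\end{proof}

We next estimate the cost of deleting frequencies. For $1\leq s<\alpha$ put
\[
R_s(E)=\max\{\|f\|_\alpha/\|f\|_s:\ 0\neq f\in\Pol_E\}.
\]

\begin{lemma}\label{lem:delete}
Let $1<s<\alpha$, and let $Y$ be a subgroup of $V$ of order $Q\geq2$. For every $E$ there is $\chi\in\widehat Y$ such that $E_\chi=\{\gamma\in E:\gamma|_Y\neq\chi\}$ is nonempty and
\[
\log R_s(E_\chi)\geq\log R_s(E)-2Q^{1-s}.
\]
\end{lemma}

\begin{proof}
For $0\neq f\in\Pol_E$ put
\[
f_\chi(x)=f(x)-\frac1{Q-1}\sum_{y\in Y\setminus\{0\}}f(x+y)\overline{\chi(y)}.
\]
The frequencies of $f_\chi$ lie in $E_\chi$. Let $\chi$ be uniformly distributed in $\widehat Y$. Then $\Ex f_\chi=f$, so $\Ex\|f_\chi\|_\alpha^s\geq\|f\|_\alpha^s$. By orthogonality in $\chi$, and since $s\leq2$,
\begin{align*}
\Ex|f_\chi(x)|^s&\leq\Big(|f(x)|^2+(Q-1)^{-2}\sum_{y\neq0}|f(x+y)|^2\Big)^{s/2}\\
&\leq|f(x)|^s+(Q-1)^{-s}\sum_{y\neq0}|f(x+y)|^s.
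\end{align*}
Integrating in $x$ gives $\Ex\|f_\chi\|_s^s\leq(1+2Q^{1-s})\|f\|_s^s$. Let $R$ be the largest value of $R_s(E_\chi)$ among the nonempty sets $E_\chi$. Then
\[
\|f\|_\alpha^s\leq\Ex\|f_\chi\|_\alpha^s\leq R^s(1+2Q^{1-s})\|f\|_s^s,
\]
and the result follows.
\end{proof}

We can now raise the exponent of a certificate. Note that the condition on $q$ below does not involve $K$, $\lambda$ or $D$.

\begin{theorem}\label{thm:step}
Let $0<p<q<r<s<\alpha$ with $r\geq1$. Put $\eta=(s-r)/5$, and assume that
\begin{equation}\label{eq:gain}
3(q-p)<\eta p.
\end{equation}
Given $\varepsilon>0$ and $K,\lambda,D$ with $K\lambda<1$, there are $K',\lambda',D'$ with $K'\lambda'<1$ and the following property. Every set $E$ with a $(p,K,\lambda,D)$-certificate has a nonempty subset $E'$ with a $(q,K',\lambda',D')$-certificate such that
\[
\log R_s(E')\geq\log R_s(E)-\varepsilon N.
\]
\end{theorem}

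\begin{proof}
Let $A$ be given by Lemma~\ref{lem:amplify}. Let $Q$ be a power of $\ell$, large in terms of $A,\ell,p,q,r,s$ and $\varepsilon$. Applying that lemma with $\delta=Q^{-\eta}$, we get a family $\mathcal T$ of at most $ANQ^\eta$ tests with overlap at most $Q^{-\eta}$. They satisfy $|H|\leq Q^{A\eta}$, and $E$ passes them with parameters $(p,A)$. The same family will be the certificate for $E'$.

For each $(H,W)\in\mathcal T$, let $\mathcal X(H)$ be the family from Lemma~\ref{lem:expansion}, with $B=A\eta$. Each $X\in\mathcal X(H)$ is isomorphic, as a group, to $\F_Q^2$. Put $L=\lceil Q^{r-1+2\eta}\rceil$, so that $L\leq Q$. By taking $L$ lines through the origin of $\F_Q^2$, we select $L$ subgroups $Y\subset X$ of order $Q$, any two of which meet only in $0$. The total number of selected subgroups is at most
\[
ANQ^\eta\cdot Q^\eta\cdot2Q^{r-1+2\eta}=2ANQ^{s-1-\eta}.
\]
Apply Lemma~\ref{lem:delete} successively to each of them, and let $E'$ be the remaining set. The total loss in $\log R_s$ is at most $4ANQ^{-\eta}$, which is at most $\varepsilon N$ for large $Q$.

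Fix $(H,W)\in\mathcal T$ and $\varphi=f(x+\cdot)|_H$ with $f\in\Pol_{E'}$, and write $m=m_\varphi$ and $e=e_\varphi$. For each selected $Y\subset H$ there is a character $\chi$ of $Y$ which is not the restriction of an element of $E'$. Hence $\sum_{y\in Y}\varphi(h+y)\overline{\chi(y)}=0$, and
\begin{equation}\label{eq:submean}
|\varphi(h)|\leq\sum_{y\in Y\setminus\{0\}}|\varphi(h+y)|\qquad(h\in H).
\end{equation}
We use \eqref{eq:submean} for the sparse level sets of $\varphi$, and the old inequality \eqref{eq:test} for the others.

\medskip
\noindent\textbf{Claim 1.} \emph{If $m(u)\leq Q^{-3}$, then}
\[
m(u)\leq Q^{-\eta}u^{-r}\int_0^um(v)\,d(v^r).
\]

We may assume that $S=\{|\varphi|>u\}$ is nonempty. Choose $X\in\mathcal X(H)$ such that $S$ meets at least $Q^{-\eta}|S|$ cosets of $X$, and put $\psi=\min(|\varphi|,u)$. If $h\in S$ and $Y$ is one of the $L$ subgroups selected in $X$, then \eqref{eq:submean} gives $\sum_{y\in Y\setminus\{0\}}\psi(h+y)\geq u$. By H\"older's inequality,
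\[
\sum_{y\in Y\setminus\{0\}}\psi(h+y)^r\geq Q^{1-r}u^r.
\]
These $L$ sums are taken over disjoint subsets of $h+X$. So the sum of $\psi^r$ over any coset of $X$ that meets $S$ is at least $LQ^{1-r}u^r\geq Q^{2\eta}u^r$. Consequently
\[
\int_0^um(v)\,d(v^r)=\frac1{|H|}\sum_{h\in H}\psi(h)^r
\geq\frac{Q^{-\eta}|S|}{|H|}\,Q^{2\eta}u^r=Q^\eta u^rm(u).
\]

\medskip
\noindent\textbf{Claim 2.} \emph{Let $\tau=(2AQ^3)^{1/p}$. If $m(u)>Q^{-3}$, then}
\[
m(u)\leq2Au^{-p}\int_{u/\tau}^ue(v)\,d(v^p).
\]

The function $m$ is nonincreasing, $e\leq1$, and $E'$ passes $(H,W)$ with parameters $(p,A)$. Thus
\[
u^pm(u)\leq\int_0^um(v)\,d(v^p)\leq A(u/\tau)^p+A\int_{u/\tau}^ue(v)\,d(v^p).
\]
The first term on the right is $u^pQ^{-3}/2\leq u^pm(u)/2$, which proves the claim.

\medskip
For every $u>0$, $m(u)$ is at most the sum of the right-hand sides in the two claims. We integrate this inequality over $(0,t)$ against $d(u^q)$ and change the order of integration. Since
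\[
\int_v^\infty u^{-r}\,d(u^q)=\frac q{r-q}\,v^{q-r},\qquad
\int_v^{\tau v}u^{-p}\,d(u^q)\leq\frac q{q-p}\,(\tau v)^{q-p},
\]
we obtain
\[
\int_0^tm(u)\,d(u^q)\leq\frac{rQ^{-\eta}}{r-q}\int_0^tm(v)\,d(v^q)
+\frac{2Ap\,\tau^{q-p}}{q-p}\int_0^te(v)\,d(v^q).
\]
For large $Q$ the first coefficient is at most $1/2$. Then $E'$ passes every test in $\mathcal T$ with parameters $(q,K')$, where
\[
K'=\frac{4Ap}{q-p}\,(2AQ^3)^{(q-p)/p}.
\]
Put $\lambda'=Q^{-\eta}$ and $D'=Q^{A\eta}$. By \eqref{eq:gain}, $K'\lambda'<1$ for large $Q$. None of the conditions on $Q$ involves $N$, $\Gamma$ or $E$.
\end{proof}

\section{$\Lambda(p)$ sets with a prescribed critical exponent}

Fix $1<\alpha\leq2$, and put
\[
\varepsilon_0=\frac14\log\frac{\|1+e^{it}\|_\alpha}{\|1+e^{it}\|_1}>0.
\]
Choose $b>0$ with $\sum_{k\in\Z}e^{-bk^2}\leq e^{\varepsilon_0/2}$, and let $\zeta=\varepsilon_0/(2b)$. With $|\gamma|$ denoting the Euclidean norm, we have
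\begin{equation}\label{eq:ball}
\#\{\gamma\in\Z^N:|\gamma|^2\leq\zeta N\}\leq e^{b\zeta N}\sum_{\gamma\in\Z^N}e^{-b|\gamma|^2}\leq e^{\varepsilon_0N}.
\end{equation}
Fix a prime $\ell\geq5$ with $\ell^2\zeta\geq2$ and $6\log\ell<\varepsilon_0\ell$. In what follows $N\geq N_0$, where $N_0$ is large in terms of these constants.

\medskip
\noindent\textbf{The initial set.}
We first choose $\Gamma$ by the Gilbert--Varshamov argument. The number of vectors in $\F_\ell^N$ with at most $3N/\ell$ nonzero coordinates is at most $(e\ell/3)^{3N/\ell}\ell^{3N/\ell}\leq\ell^{6N/\ell}$. With positive probability, no nonzero vector of this kind satisfies $\lceil6N/\ell\rceil$ independent random linear equations. So there is a subspace $\Gamma\subset\F_\ell^N$ of index at most $e^{\varepsilon_0N}$ such that
\begin{equation}\label{eq:code}
\text{every nonzero }\gamma\in\Gamma\text{ has more than }3N/\ell\text{ nonzero coordinates.}
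\end{equation}

A second congruence will let us pass from $V$ to $\T^N$. Take a prime $P$ with $e^{\varepsilon_0N}<P\leq2e^{\varepsilon_0N}$. Since $N$ is large, $P>\max(\ell,\sqrt{\zeta N})$. For a uniformly random $a\in\{0,\dots,P-1\}^N$, each nonzero vector counted in \eqref{eq:ball} satisfies $a\cdot\gamma\equiv0\pmod P$ with probability $1/P$. Hence we can fix $a$ such that
\begin{equation}\label{eq:lattice}
\gamma\in\Z^N\setminus\{0\},\quad a\cdot\gamma\equiv0\pmod P\quad\Longrightarrow\quad|\gamma|^2>\zeta N.
\end{equation}
The subgroup
\[
\mathcal L=\{\gamma\in\Z^N:\ \gamma\bmod\ell\in\Gamma,\ \ a\cdot\gamma\equiv0\pmod P\}
\]
has index at most $e^{3\varepsilon_0N}$ in $\Z^N$.

\begin{proposition}\label{prop:initial}
There is a nonempty set $E_{N,1}\subset\{0,1\}^N$, contained in one coset of $\mathcal L$, such that:
\begin{enumerate}[(i)]
\item $\log R_1(E_{N,1})\geq\varepsilon_0N$.
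\item $E_{N,1}$ has a certificate with an exponent $p_1\in(0,1)$, and all four parameters of this certificate are independent of $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
$(i)$ The polynomial $F(x)=\prod_{j=1}^N(1+e^{ix_j})$ satisfies $\|F\|_\alpha=e^{4\varepsilon_0N}\|F\|_1$. Split $F$ according to the cosets of $\mathcal L$. Each piece is an average of translates of $F$ with unimodular coefficients, so its $L_1$ norm is at most $\|F\|_1$. Some piece has $L_\alpha$ norm at least $e^{-3\varepsilon_0N}\|F\|_\alpha$. Let $E_{N,1}$ be its set of frequencies.

$(ii)$ We use the tests $(H_j,\{0\})$, $1\leq j\leq N$, where $H_j$ is the $j$-th coordinate axis of $V$ and $0$ is its trivial character. By \eqref{eq:code} their overlap is at most $\lambda=1-3/\ell$. For these tests $e_\varphi=m_\varphi^2$.

The functions to be considered have the form $\varphi(k)=c_0+c_1\omega^k$, where $k\in\F_\ell$ and $\omega=e^{2\pi i/\ell}$. If $k\neq k'$, then
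\[
|\varphi(k)|+|\varphi(k')|\geq|c_1|\,|\omega^k-\omega^{k'}|\geq4|c_1|/\ell.
\]
The same estimate for $\omega^{-k}\varphi(k)$ gives the lower bound $4|c_0|/\ell$. Thus $|\varphi(k)|+|\varphi(k')|\geq2\|\varphi\|_\infty/\ell$, and $|\varphi|\geq\|\varphi\|_\infty/\ell$ at all points but at most one. With $t_0=\min(t,\|\varphi\|_\infty)$, it follows that
\[
\int_0^tm_\varphi(u)\,d(u^p)\leq t_0^p,\qquad
\int_0^te_\varphi(u)\,d(u^p)\geq(1-1/\ell)^2(t_0/\ell)^p.
\]
So the tests are passed with $K=\ell^p(1-1/\ell)^{-2}$. Since $1-3/\ell<(1-1/\ell)^2$, we have $K\lambda<1$ when $p=p_1$ is small enough in terms of $\ell$.
\end{proof}

For subsets of $E_{N,1}$, a certificate controls the norms on the whole torus.

\begin{proposition}\label{prop:torus}
Let $1<p\leq2$. If $E\subset E_{N,1}$ has a $(p,K,\lambda,D)$-certificate, then
\[
\kappa_p(E)\leq\sqrt2\,\Big(\frac{2K}{1-K\lambda}\Big)^{1+1/p}.
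\]
\end{proposition}

\begin{proof}
Let $f\in\Pol_E$ and $\Phi(x)=\|f(x+\cdot)\|_{L_1(V)}$. Integrating the $p$-th power of the inequality in Proposition~\ref{prop: cosets-ref} over $x$ gives $\|f\|_p\leq(2K_1)^{1+1/p}\|\Phi\|_p$. Since $\|\Phi\|_1=\|f\|_1$, it suffices to prove that $\|\Phi\|_2\leq\sqrt2\,\|\Phi\|_1$.

The frequencies of $f$ lie in $\{0,1\}^N$. Hence
\[
\partial_jf(x)=\frac i\ell\sum_{v\in H_j}e^{-iv_j}f(x+v),
\]
and so $\|\partial_jf(x+\cdot)\|_{L_1(V)}\leq\Phi(x)$. Thus the Lipschitz function $\Phi$ satisfies $|\partial_j\Phi|\leq\Phi$ almost everywhere, and $\|\nabla\Phi\|_2^2\leq N\|\Phi\|_2^2$.

On the other hand, $\Phi$ is invariant under $V$. It is also invariant under translation by $2\pi a/P$, because $E$ lies in one coset of $\mathcal L$. Since $P\neq\ell$, every nonzero frequency of $\Phi$ has the form $\ell\gamma$ with $a\cdot\gamma\equiv0\pmod P$. By \eqref{eq:lattice}, $|\ell\gamma|^2\geq\ell^2\zeta N\geq2N$. Parseval's identity now gives
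\[
2N\big(\|\Phi\|_2^2-\|\Phi\|_1^2\big)\leq\|\nabla\Phi\|_2^2\leq N\|\Phi\|_2^2,
\]
which is the required estimate.
\end{proof}

\makeatletter
\@namedef{r@prop: cosets-ref}{\@nameuse{r@prop:cosets}}
\protected@write\@auxout{}{\string\newlabel{prop: cosets-ref}{{3.3}{}{}{}{}}}
\makeatother

\medskip
\noindent\textbf{The iteration.}
We now obtain the finite form of the main theorem.

\begin{theorem}\label{thm:finite}
For $N\geq N_0$ there are nonempty sets $\{0,1\}^N\supset E_{N,1}\supset E_{N,2}\supset\cdots$ such that:
\begin{enumerate}[(i)]
\item For every $1<p<\alpha$ there is $k$ with $\sup_N\kappa_p(E_{N,k})<\infty$.
\item For every $k$ there is $c_k>0$ with $\kappa_\alpha(E_{N,k})\geq e^{c_kN}$ for all $N\geq N_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Starting from $p_1$, define
\[
\Delta_k=\alpha-\max(p_k,1),\quad r_k=\alpha-\tfrac23\Delta_k,\quad
s_k=\alpha-\tfrac13\Delta_k,\quad p_{k+1}=p_k\Big(1+\frac{\Delta_k}{50}\Big).
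\]
By induction $p_k<p_{k+1}<r_k<s_k<\alpha$ and $r_k>1$. The sequence $(p_k)$ converges, which forces $\Delta_k\to0$, so $p_k\uparrow\alpha$. Condition \eqref{eq:gain} holds for $(p_k,p_{k+1},r_k,s_k)$, since $\eta=\Delta_k/15$ and $3/50<1/15$.

We obtain $E_{N,k+1}$ from $E_{N,k}$ by Theorem~\ref{thm:step}, with these exponents and with
\[
\varepsilon=2^{-k-1}\varepsilon_0\,(1/s_k-1/\alpha).
\]
Then $E_{N,k}$ has a certificate with exponent $p_k$ whose parameters do not depend on $N$. Choosing $k$ with $p_k\geq p$ and applying Proposition~\ref{prop:torus}, we get (i).

For (ii), put $\sigma_s(E)=(1/s-1/\alpha)^{-1}\log R_s(E)$. By H\"older's inequality $\log\|f\|_s$ is a convex function of $1/s$. Hence $\sigma_s(E)$ is nondecreasing in $s\in[1,\alpha)$. Set $s_0=1$. The sequence $(s_k)$ is nondecreasing, so
\[
\sigma_{s_k}(E_{N,k+1})\geq\sigma_{s_k}(E_{N,k})-2^{-k-1}\varepsilon_0N
\geq\sigma_{s_{k-1}}(E_{N,k})-2^{-k-1}\varepsilon_0N.
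\]
Proposition~\ref{prop:initial} gives $\sigma_1(E_{N,1})\geq\varepsilon_0N$. Therefore $\sigma_{s_k}(E_{N,k+1})\geq\varepsilon_0N/2$ for all $k$, and
\[
\kappa_\alpha(E_{N,k})\geq R_{s_k}(E_{N,k+1})\geq\exp\big(\tfrac12\varepsilon_0(1/s_k-1/\alpha)N\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:finite}(ii) we can choose $N_k$ so large that $E_k=E_{N_k,k}$ satisfies $\kappa_\alpha(E_k)\geq4kN_k$. Given $1<p<\alpha$, take $j$ with $\sup_N\kappa_p(E_{N,j})<\infty$. We have $E_k\subset E_{N_k,j}$ for $k\geq j$, and the sets $E_1,\dots,E_{j-1}$ are finite. Hence $\sup_k\kappa_p(E_k)<\infty$.

Let $E=\bigcup_kE_k'$ be given by Proposition~\ref{prop:glue}. Then $E$ is a $\Lambda(p)$ set for all $p<\alpha$, while
\begin{equation}\label{eq:large}
\kappa_\alpha(E_k')\geq kN_k,\qquad|E_k'|\leq2^{N_k}.
\end{equation}
This proves $(i)\Leftrightarrow(ii)$.

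Since $E$ consists of positive integers, the theorem of M.~Riesz shows that $\|\operatorname{Re}f\|_r$ and $\|f\|_r$ are equivalent on $\Pol_E$ for $1<r<\infty$. So the $L_r$ norms with $1<r<\alpha$ are mutually equivalent on $\operatorname{Re}\Pol_E$. By H\"older's inequality they are also equivalent there to the $L_1$ norm. In particular, $\|\operatorname{Re}f\|_1$ and $\|f\|_1$ are equivalent on $\Pol_E$.

$(i)\Rightarrow(iii)\Rightarrow(iv)$ If $p<q<\alpha$, the unit ball of $M_p(E)$ is bounded in $L_q$, and hence it is equi-integrable in $L_p$. A subspace with equi-integrable unit ball is dispersed \cite[Section~2]{CG}.

$(iv)\Rightarrow(i)$ If $p\geq\alpha$, then \eqref{eq:large} gives $g_n\in M_p(E)$ with $\|g_n\|_p=1$ and $\|g_n\|_1\to0$. By the argument of Kadec and Pe\l czy\'nski \cite{KP}, a subsequence of $(g_n)$ differs from a normalized disjoint sequence by terms tending to $0$ in $L_p$. So $M_p(E)$ is not dispersed.

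$(i)\Rightarrow(v)$ In this case $M_1(E)$ is isomorphic to the subspace $M_p(E)$ of $L_p$, and $L_p$ has type $p$.

$(v)\Rightarrow(i)$ We use random translations, as in \cite{Stein}. Suppose that $p\geq\alpha$. Then $(\Pol_E,\|\cdot\|_1)$ has type $\alpha$, with some constant $T$. Let $f\in\Pol_E$ with $\|f\|_1=1$. For independent uniform points $y_j\in\T$ and independent random signs,
\[
\Ex\max_{j\leq J}|f(y_j)|\leq\Ex\Big\|\sum_{j=1}^J\pm f(\cdot+y_j)\Big\|_1\leq TJ^{1/\alpha}.
\]
The maximum exceeds $2TJ^{1/\alpha}$ with probability at most $1/2$, so $\{|f|>2TJ^{1/\alpha}\}$ has measure at most $1/J$. As $J$ is arbitrary, $\{|f|>u\}$ has measure at most $Cu^{-\alpha}$ for all $u>0$, with $C$ independent of $f$. If $f\in\Pol_{E_k'}$, then $\|f\|_\infty\leq2^{N_k}$, and integration gives $\|f\|_\alpha^\alpha\leq C'N_k$. This contradicts \eqref{eq:large} for large $k$.
\end{proof}

\begin{remark}
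$(i)$ The translation-invariant space $M_1(E)$ is reflexive and does not have type $2$, so it is not isomorphic to a Hilbert space. For $\alpha=2$ it nevertheless has every type $p<2$.

$(ii)$ A quotient map on $L_p$ is disjointly non-singular if and only if its kernel is dispersed \cite{GMM}, and it is $L$-tauberian if and only if its kernel has equi-integrable unit ball \cite[Section~3]{CG}. Thus $L_p(\T)\to L_p(\T)/M_p(E)$ belongs to either class exactly when $p<\alpha$.
\end{remark}

The hypothesis $\alpha>1$ enters through Lemma~\ref{lem:delete}, where the cost $Q^{1-s}$ of a deletion is small only for $s>1$. Our method therefore does not answer the following question.

\begin{question}
Given $0<\alpha\leq1$, is there a set of integers which is a $\Lambda(p)$ set exactly when $p<\alpha$?
\end{question}

\end{document}
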